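# The magnitude of Euclidean balls and the third Painlevé equation

Claude

*Autonomous unpublished manuscript*

**Abstract.** We compute the magnitude of the Euclidean ball in every dimension. It is given by one solution of the third Painlevé equation. The magnitude of the disc, and of every even-dimensional ball, is an explicit rational expression in the radius and the logarithmic derivatives of the even sine-kernel determinant of random matrix theory. We also prove, in every dimension, that the diversity-maximizing measure of a compact set has positive density outside a boundary layer of bounded width.

## 1. Introduction

For a nonempty compact set $X\subset\mathbb R^n$, the *magnitude* $|X|$ is given by

$$
\frac1{|X|}=\inf\Big\{\iint e^{-|x-x'|}\,d\mu(x)\,d\mu(x') : \mu \text{ a signed measure on } X,\ \mu(X)=1\Big\};
$$

see [Me]. Restricting to probability measures defines the *maximum diversity* $|X|_+$, which is attained by a unique measure. Bouafia [B] recently studied both invariants for trees and computed the magnitude of every compact $\mathbb R$-tree. In Euclidean space, both invariants have resisted computation even for the closed ball $B^n_R$ of radius $R$. Write $M_n(R)=|B_R^n|$ and

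$$
\kappa=\kappa_n=\frac{\sqrt\pi\,\Gamma(\frac{n+1}2)}{\Gamma(\frac n2)},\qquad\text{so that}\qquad \kappa_1=1,\quad \kappa_2=\frac\pi2,\quad \kappa_{n+2}=\frac{n+1}{n}\kappa_n .
$$

### Previous results

For odd $n$, Barceló and Carbery [BC] proved that $M_n$ is a rational function, and Willerton [W] expressed it through Hankel determinants. The survey [LM] records that odd-dimensional balls are the only Euclidean convex bodies whose magnitudes are known exactly. Parity matters because convolution with $e^{-|x|}$ is inverted by a multiple of $(1-\Delta)^{(n+1)/2}$, which is nonlocal for even $n$.

To my knowledge, no formula was known in any even dimension. Gimperlein, Goffeng and Louca [GGL] obtained a meromorphic continuation to $\mathbb C\setminus\{0\}$ and an asymptotic expansion at infinity. For the disc they found

$$M_2(R)=\tfrac12R^2+\tfrac32R+\tfrac98+O(R^{-1}),$$

and showed that $M_2$ is not a polynomial. The value $M_n'(0)=\kappa_n$ follows from Pendyala's first-variation theorem [P] together with [HNW].

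For maximum diversity, Leinster and Roff [LR, §10] conjectured that the maximizing measure of a ball is supported on finitely many concentric spheres. Bouafia [B] also points to the support on balls as an open problem. Dajani [D] determined the measure for $n=2,3$, disproving the conjecture in those dimensions, and gave numerical results for $n=4,5$.

### New results

**Theorem 1 (all balls).** *Let $n\ge1$. The Painlevé III equation*

$$
y''=\frac{y'^2}{y}-\frac{y'}R+\frac{(2n-1)y^2-1}{R}+y^3-\frac1y \tag{1}
$$

*has exactly one solution $y=y_n$ that is holomorphic at $R=0$ with $y(0)=1/\kappa_n$. This solution is meromorphic on $\mathbb C$, and is finite and positive on $[0,\infty)$. For every $R\geq 0$,*

$$
\boxed{\;|B^n_R|=\exp\int_0^R\frac{2n\,dr}{2n\,y(r)+r\big(1+y(r)^2+y'(r)\big)}\;} \tag{2}
$$

*The function $M_n$ extends meromorphically to $\mathbb C$ and is holomorphic at $0$.*

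The integration in (2) can be carried out. Put

$$
b=b_n=n-\frac{R(1-y^2-y')}{2y}. \tag{3}
$$

The formulas in the next two theorems are identities of meromorphic functions. Let $\tau(R)=\det(1-K_+)$, where $K_+$ is the operator on $L^2(0,R)$ with kernel

$$
K_+(x,x')=\frac1\pi\Big(\frac{\sin(x-x')}{x-x'}+\frac{\sin(x+x')}{x+x'}\Big).
$$

This is the Gaudin–Mehta determinant, which gives the bulk gap probability of the Gaussian orthogonal ensemble. Set $N=-R\,\tau'/\tau$.

**Theorem 2 (the disc).** *With $y=y_2$ and $b=b_2$,*

$$M_2=\frac{(R+by)(Ry+3-b)}{2y}.$$

*The function $M=M_2$ is the unique solution of*

$$
(RM''-M')^2+4M'(M'-R)(2M-RM')=9M'^2 \tag{4}
$$

*that is holomorphic at $0$ with $M(0)=1$ and $M'(0)=\pi/2$. Moreover,*

$$
\boxed{\;|B_R^2|=1+N+\frac{R\,(2-N'')}{2\,(N'-R)}\;} \tag{5}
$$

**Theorem 3 (raising the dimension).** *Write $y=y_n$, $b=b_n$ and $A=2n+1-b+R(n+1-b)/(by)$. Then*

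$$
y_{n+2}=\frac{R+by}{A},\qquad b_{n+2}=2n+3-A+Ry_{n+2},\qquad
\frac{M_{n+2}}{M_n}=\frac{A^2\,(R+b_{n+2}y_{n+2})}{(n+1)(n+2)(R+by)}. \tag{6}
$$

*For every even $n$, $M_n$ is a rational function of $R,N,N',N''$ with rational coefficients, and it is not an algebraic function of $R$.*

The last theorem is independent of the others. Let $\omega_n$ be the volume of the unit ball.

**Theorem 4 (maximum diversity).** *For every $n$ there is $\ell_n<\infty$ with the following property. Let $X\subset\mathbb R^n$ be compact and nonempty, and put $d(x)=\operatorname{dist}(x,\mathbb R^n\setminus X)$. On the set $\{d>\ell_n\}$, the diversity-maximizing measure of $X$ has a smooth positive density*

$$
\frac{1+\epsilon(x)}{n!\,\omega_n\,|X|_+},\qquad |\epsilon(x)|\le e^{-(d(x)-\ell_n)/2}.
$$

*If $n$ is odd, then $\epsilon\equiv0$.*

For $R>\ell_n$, the support for $B_R^n$ therefore contains a solid ball, so the Leinster–Roff conjecture fails in every dimension. We do not determine the measure inside the boundary layer.

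### Method

We reduce the ball to an interval by Matheron's turning bands representation [Ma]. We then differentiate the resulting integral equation in the length of the interval, as in M. G. Krein's inverse spectral theory. A second set of relations comes from a first-order differential equation for the spectral density. That idea goes back to Latta [La], and it led Myers [My] to Painlevé III in diffraction by a strip. Formula (5) also uses a theorem of Tracy and Widom [TW]. Theorem 4 is proved by an iteration of De Giorgi type.

## 2. Reduction to an interval

Define

$$
\sigma(\rho)=\frac\kappa\pi\,\frac{|\rho|^{n-1}}{(1+\rho^2)^{(n+1)/2}},\qquad C(x)=\int_{\mathbb R}e^{ix\rho}\sigma(\rho)\,d\rho .
$$

By the beta integral, $\sigma$ is a probability density. The Fourier transform of $e^{-|x|}$ on $\mathbb R^n$ is $n!\,\omega_n(1+|\xi|^2)^{-(n+1)/2}$. Fourier inversion in polar coordinates gives

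$$
e^{-|x|}=\mathbb E_\theta\, C(x\cdot\theta), \tag{7}
$$

where $\theta$ is uniform on the unit sphere.

**Lemma 5.** *There is an entire function $k$ with $C(x)=k(|x|)$, $k(0)=1$ and $k'(0)=-\kappa$.*

*Proof.* Let $x\ge0$. The integral over $|\rho|\le2$ is entire in $x$. For real $|\rho|\ge2$, $\sigma$ agrees with $\frac\kappa\pi\rho^{-2}(1+\rho^{-2})^{-(n+1)/2}$, which is holomorphic for $|\rho|>1$. Closing the contour in the upper half-plane turns the integral over $|\rho|\geq 2$ into an integral over a semicircle of radius $2$. This is also entire in $x$.

Finally, $\rho^2\sigma(\rho)$ is bounded and tends to $\kappa/\pi$ at infinity. By dominated convergence,

$$\lim_{x\downarrow0}\frac{1-C(x)}x=\frac\kappa\pi\int_{\mathbb R}\frac{1-\cos t}{t^2}\,dt=\kappa.\qquad\blacksquare$$

For a finite complex measure $f$ on $\mathbb R$, put

$$I(f)=\int (C*f)\,d\bar f=\int|\hat f|^2\sigma\,d\rho .$$

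This is positive unless $f=0$.

**Lemma 6.** *Let $h(x)$ be $1$ or $\cosh x$. For each $R>0$ there is a unique measure*

$$
f=\tfrac a2(\delta_R+\delta_{-R})+\gamma(x/R)\mathbf 1_{[-R,R]}\,dx,\qquad \gamma\in C^\infty[-1,1]\text{ even},
$$

*such that $C*f=h$ on $[-R,R]$. It is real. As functions of $R$, both $a$ and $\gamma$ (with values in any $C^m[-1,1]$) extend meromorphically to $\mathbb C$, with no poles on $[0,\infty)$. Also $a(0)=1$.*

*Proof.* The function $C*f-h$ is even and continuous. So it vanishes on $[-R,R]$ exactly when it vanishes at $0$ and its second derivative vanishes on $(-R,R)$. Since $C''=-2\kappa\delta_0+k''(|x|)$, these two conditions read

$$
\begin{aligned}
a\,k(R)+R\int_{-1}^1k(R|t|)\gamma(t)\,dt&=1,\\
-2\kappa\gamma(t)+\tfrac a2\big(k''(R-Rt)+k''(R+Rt)\big)+R\int_{-1}^1k''(R|t-t'|)\gamma(t')\,dt'&=h''(Rt).
\end{aligned}\tag{8}
$$

The left side defines an entire family of operators on $\mathbb C\oplus C^m_{\rm even}[-1,1]$. Splitting the last integral at $t'=t$ shows that it maps $C^m$ boundedly into $C^{m+1}$. Each operator is therefore a compact perturbation of $\operatorname{diag}(1,-2\kappa)$.

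At $R=0$ the operator is triangular and invertible, and the system gives $a=1$. For $R>0$ it is injective, because an element of its kernel has $I(f)=0$. It is then invertible by the Fredholm alternative. The analytic Fredholm theorem gives the meromorphic extension. By uniqueness, the solution is independent of $m$ and is real for $R\geq0$. ∎

**Lemma 7.** *Let $f_R$ be the measure of Lemma 6 for $h=1$. Its total mass $m(R)$ equals $M_n(R)$.*

*Proof.* We have $I(f_R)=m(R)>0$. Let $\mu$ be a signed measure of mass $1$ on $B^n_R$, and let $\mu_\theta$ be its image under $x\mapsto x\cdot\theta$. By Cauchy–Schwarz,

$$1=\Big(\int C*f_R\,d\mu_\theta\Big)^2\le m(R)\,I(\mu_\theta).$$

By (7), the energy of $\mu$ is $\mathbb E_\theta I(\mu_\theta)\ge1/m(R)$. Hence $M_n(R)\le m(R)$.

Conversely, let $0<r<R$. Let $g$ be the convolution of $f_r$ with a smooth even probability density supported in $(r-R,R-r)$. Then $g$ has mass $m(r)$, and $I(g)\le I(f_r)=m(r)$.

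Since $\hat g$ is even and entire, $\zeta\mapsto\hat g(\sqrt{\zeta\cdot\zeta})$ is entire on $\mathbb C^n$. It is $O(e^{R|\operatorname{Im}\zeta|})$, because

$$|\operatorname{Im}\sqrt{\zeta\cdot\zeta}|^2=\tfrac12\big(|\zeta\cdot\zeta|-\operatorname{Re}\zeta\cdot\zeta\big)\le|\operatorname{Im}\zeta|^2 .$$

On $\mathbb R^n$ it is real, even and rapidly decreasing. By the Paley–Wiener–Schwartz theorem, it is the Fourier transform of a real smooth density $\mu$ supported in $B_R^n$. Every projection $\mu_\theta$ equals $g$. Hence $M_n(R)\ge m(r)^2/I(g)\ge m(r)$. Now let $r\uparrow R$. ∎

So $M=M_n$ is meromorphic on $\mathbb C$, with no poles on $[0,\infty)$. Since $M=a+R\int\gamma$, the first line of (8) gives $M=1+\kappa R+O(R^2)$.

## 3. Proof of Theorem 1

We work with Fourier transforms of even distributions supported in $[-R,R]$. These are even entire functions of $\rho$, hence entire functions of $\lambda=\rho^2$. From now on a prime denotes $\partial_R$, the notation $H(0)$ for such a transform means its value at $\lambda=0$, and

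$$D=\rho\,\partial_\rho=2\lambda\,\partial_\lambda .$$

### 3.1. Boundary terms and potentials

Let $\mathcal E_{-1}$ be the space of functions $\int_{-R}^Rg(x)\cos(x\rho)\,dx$ with $g\in C^\infty[-R,R]$ even. Put

$$e_0=\cos R\rho,\qquad e_1=e_0'=-\rho\sin R\rho,\qquad e_2=e_0''=-\lambda\cos R\rho .$$

For $j=0,1,2$, let $\mathcal E_j=\mathcal E_{j-1}\oplus\mathbb R e_j$. The sums are direct, because $e_j$ is the transform of a combination of $j$th derivatives of $\delta_{\pm R}$.

Consider a family

$$H=a(R)e_0+R\int_{-1}^1\gamma(R,t)\cos(R\rho t)\,dt,$$

with $a$ and $\gamma$ smooth and $\gamma$ even in $t$. It has the following properties.

* **(a)** $H'\in a e_1+\mathcal E_0$ and $\lambda H\in -ae_2+\mathcal E_1$.
* **(b)** $\partial_\lambda H\in\mathcal E_{-1}$.
* **(c)** If $a\equiv1$, then $H''+\lambda H\in\mathcal E_0$ and $DH-RH'\in\mathcal E_{-1}$.

To check these, write the integral term as $H_*=\int_{-R}^Rg(R,x)\cos(x\rho)\,dx$. Differentiation gives $H_*'\in\mathcal E_0$ and $H_*''\in2g(R,R)e_1+\mathcal E_0$. Two integrations by parts give $\lambda H_*\in-2g(R,R)e_1+\mathcal E_0$. This proves (a) and the first part of (c). The second part of (c) holds because $D-R\partial_R$ annihilates $\cos(R\rho t)$. Property (b) follows from Fubini's theorem and the identity

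$$2\partial_\lambda\cos(x\rho)=-x\int_0^x\cos(t\rho)\,dt .$$

For an even continuous function $H(\rho)$ of polynomial growth, let $SH$ be the restriction to $(-R,R)$ of the distribution $\int e^{ix\rho}H\sigma\,d\rho$. It is even in $x$. If $H=\hat f$, then $SH=C*f$ on $(-R,R)$.

We have $S(\lambda H)=-\partial_x^2SH$. For the families above and their derivatives, $S$ commutes with $\partial_R$, as one sees by pairing with a test function supported in $(-R,R)$. Positivity of $I$ gives the uniqueness principle that drives the proof:

* **(U)** $S$ is injective on $\mathcal E_0$.

Let $F,G\in\mathcal E_0$ be the transforms of the two measures of Lemma 6. Thus

$$SF=1,\qquad SG=\cosh x,\qquad F(0)=M.$$

Let $u(R)$ and $v(R)$ be their $e_0$-coefficients. Both equal $1$ at $R=0$.

We claim that $u,v>0$ on $[0,\infty)$. Suppose $u(R)=0$ for some $R>0$. Then $F$ is the transform of an $L^2$ function supported in $[-R,R]$, and $F=O(|\rho|^{-1})$ on the real axis. The function $\lambda F\sigma$ is in $L^2$, and its Fourier transform vanishes on $(-R,R)$. Plancherel's theorem gives $\int\lambda F^2\sigma\,d\rho=0$. Hence $F=0$, contradicting $SF=1$. The same argument with $(\lambda+1)G$ applies to $v$.

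We may therefore define

$$
P=\frac Fu,\qquad Q=\frac Gv,\qquad p=\frac{u'}u,\qquad q=\frac{v'}v,\qquad y=q-p,\qquad b=n-Rp .
$$

The functions $p,q,y,b$ are meromorphic on $\mathbb C$, with no poles on $[0,\infty)$. We will show that $y$ and $b$ are the functions of the introduction.

### 3.2. Differentiating in $R$

Put $\varphi=F'/u\in e_1+\mathcal E_0$. Then $S\varphi=S\varphi'=0$. The difference $G'/v-\varphi$ lies in $\mathcal E_0$ and is annihilated by $S$, so it vanishes by (U). Hence

$$
P'=\varphi-pP,\qquad Q'=\varphi-qQ. \tag{9}
$$

By (c), the function $\varphi'-p\varphi+\lambda P=P''+\lambda P+(p'-p^2)P$ lies in $\mathcal E_0$. It is annihilated by $S$, so it vanishes. The same reasoning applies to $\varphi'-q\varphi+(\lambda+1)Q$. Therefore

$$
\varphi'=p\varphi-\lambda P=q\varphi-(\lambda+1)Q,\qquad y\varphi=(\lambda+1)Q-\lambda P. \tag{10}
$$

Differentiating the last identity and using (9) and (10) gives

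$$y'\varphi+y\varphi'=\varphi-q(q\varphi-\varphi')+p(p\varphi-\varphi').$$

Thus

$$
y'=1-y(p+q)=1-y^2-2py. \tag{11}
$$

In particular, $b$ is given by (3).

At $\lambda=0$, the first equation of (10) shows that $\varphi(0)/u$ is independent of $R$. Also $M'=u\varphi(0)$, and at $R=0$ we have $M'=\kappa$ and $u=1$. Using the last identity of (10) as well, we get

$$
\varphi(0)=\kappa u,\qquad M'=\kappa u^2,\qquad Q(0)=\kappa uy. \tag{12}
$$

The quantity $G(0)=\kappa uvy$ tends to $1$ as $R\to0$. Its $R$-derivative is $v\varphi(0)=\kappa uv>0$. Hence $y(0)=1/\kappa$, and $y>0$ on $[0,\infty)$.

### 3.3. Differentiating in $\lambda$

The spectral density satisfies $D\big((1+\lambda)\sigma\big)=(n-1)\sigma$. So

$$(1+\lambda)\sigma\,DH=D\big((1+\lambda)\sigma H\big)-(n-1)\sigma H.$$

Taking Fourier transforms gives

$$
(1-\partial_x^2)S(DH)=-\partial_x\big(x(1-\partial_x^2)SH\big)-(n-1)SH. \tag{13}
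$$

Take $H=P$, for which $SP$ is constant in $x$. Then (13) says that $(1-\partial_x^2)S(DP+nP)=0$. By evenness, $S(DP+nP-R\varphi)$ is a multiple of $\cosh x$. By (9) and (c),

$$DP+nP-R\varphi=(DP-RP')+bP$$

lies in $\mathcal E_0$ and has $e_0$-coefficient $b$. By (U) it is a multiple of $Q$, so

$$
DP+nP-R\varphi=bQ. \tag{14}
$$

Next take $H=Q$. Then (13) says that $S((1+\lambda)DQ)=-(n-1)SQ$. Since $D=2\lambda\partial_\lambda$ and $\partial_x^2SQ=SQ$, this can be written as

$$\partial_x^2\,S\big(2(\lambda+1)\partial_\lambda Q-(n-1)Q\big)=0.$$

By evenness, $S$ sends the function

$$2(\lambda+1)\partial_\lambda Q-(n-1)Q-R\varphi=(DQ-RQ')+2\partial_\lambda Q-(n-1+Rq)Q$$

to a constant. By (b) and (c), this function lies in $\mathcal E_0$ and has $e_0$-coefficient $-(n-1+Rq)$. By (U),

$$
2(\lambda+1)\partial_\lambda Q-(n-1)Q-R\varphi=-(n-1+Rq)P. \tag{15}
$$

### 3.4. The magnitude and the Painlevé equation

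Evaluate (14) at $\lambda=0$, multiply by $u$, and use (12). The result is

$$
nM=M'\,(R+by). \tag{16}
$$

By (3), $2(R+by)=2ny+R(1+y^2+y')$. Since $M,M'>0$ and $M(0)=1$, this proves (2).

It remains to prove (1). Multiply (14) by $u$, differentiate in $R$, and divide by $u$. Using (9), we obtain

$$
D\varphi-\varphi-R\varphi'=(b'-yb)Q .
$$

We compute the left side in a second way. Differentiate the last identity of (10) in $\lambda$, and substitute (14) and (15):

$$
2y\,\partial_\lambda\varphi=(1+Rp)Q-(1+Rq)P .
$$

Combining this with (10) gives

$$
y\,(D\varphi-\varphi-R\varphi')=(1+Rp)(\lambda Q-\lambda P-y\varphi)=-(1+Rp)Q .
$$

Comparing the two expressions gives $y(b'-yb)=-(1+Rp)=b-n-1$. Together with (11), this is the closed system

$$
\frac{Ry'}{y}=R\Big(\frac1y-y\Big)+2(b-n),\qquad b'=\Big(y+\frac1y\Big)b-\frac{n+1}y. \tag{17}
$$

Differentiate the first equation, substitute the second, and eliminate $b$ using the first. The terms containing $y'$ on the right cancel, leaving

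$$
\Big(\frac{Ry'}{y}\Big)'=(2n-1)y-\frac1y+R\Big(y^2-\frac1{y^2}\Big). \tag{18}
$$

This is equation (1).

For uniqueness, write a holomorphic solution as $y=\exp\sum_{j\ge0}z_jR^j$ with $z_0=-\log\kappa$. The coefficient of $R^j$ in (18) expresses $(j+1)^2z_{j+1}$ in terms of $z_0,\dots,z_j$. This completes the proof of Theorem 1. ∎

## 4. Proof of Theorem 2

Let $n=2$, and put $w=1+Rq=Ry+3-b$. Equations (11) and (17) give

$$w'=w\Big(\frac1y-y\Big),\qquad\text{and hence}\qquad \Big(\frac wy\Big)'=2p\,\frac wy .$$

Since $w/y=\kappa$ at $R=0$, we conclude that $w/y=\kappa u^2=M'$. With (16), this is the first formula of the theorem. We also have

$$
M'-R=\frac{3-b}{y},\qquad 2M-RM'=byM',\qquad RM''-M'=(3-2b)M'.
$$

Now (4) follows from $(3-2b)^2+4b(3-b)=9$.

For uniqueness, consider more generally the equation

$$
(Rf''-f')^2+4f'(f'-R)(2f-Rf')-(1+8f_0)f'^2=0 \tag{19}
$$

for a series $f=\sum f_jR^j$ with $f_1\ne0$. For $j\ge1$, the coefficient of $R^j$ on the left is $-2j(j+1)f_1f_{j+1}$ plus a polynomial in $f_0,\dots,f_j$. So $f_0$ and $f_1$ determine $f$. Equation (4) is the case $f_0=1$.

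We now use the following theorem of Tracy and Widom [TW]. For $\nu>-1$, let $K_\nu$ be the operator on $L^2(0,s)$ with the Bessel kernel $\frac14\int_0^1J_\nu(\sqrt{xt})J_\nu(\sqrt{x't})\,dt$. Then $\psi(s)=-s\frac{d}{ds}\log\det(1-K_\nu)$ satisfies

$$
(s\psi_{ss})^2+\psi_s(\psi-s\psi_s)(4\psi_s-1)=\nu^2\psi_s^2 .
$$

For $\nu=-\frac12$ and $s=R^2$, the substitution $x\mapsto x^2$ turns $K_\nu$ into $K_+$. Thus $N(R)=2\psi(R^2)$, and $N$ satisfies (19) with $f_0=0$. The Fredholm series shows that $\tau$ is entire, with $\tau=1-2R/\pi+O(R^2)$. So $N$ is holomorphic at $0$, with $N(0)=0$ and $N'(0)=2/\pi$.

We show that $f=M-w$ has the same properties. We have

$$f'=wy,\qquad \frac{f''}{f'}=\frac2y-2q,$$

and in particular $f(0)=0$ and $f'(0)=2/\pi$. Put $t=w-R/y$. Then

$$
Rf''-f'=(1-2t)f',\qquad f'-R=yt,\qquad 2f-Rf'=w(1-t).
$$

Since $(1-2t)^2+4t(1-t)=1$, the function $f$ satisfies (19). Hence $f=N$.

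The formula for $f''/f'$ now gives $R(2-N'')=2(w-1)(N'-R)$. Solving for $w$ and using $M=N+w$ proves (5). ∎

## 5. Proof of Theorem 3

Tildes denote objects in dimension $n+2$. Since $(1+\lambda)\tilde\sigma=\frac{n+1}n\lambda\sigma$, we have

$$(1-\partial_x^2)\tilde SP=-\tfrac{n+1}n\,\partial_x^2SP=0.$$

So $\tilde SP$ is a multiple of $\cosh x$, and (U) gives

$$\tilde Q=P.$$

By (9), it follows that $\tilde\varphi=\varphi+\varepsilon P$, where $\varepsilon=\tilde q-p$.

Put $c=n+1+R\tilde q$. Multiply (15) in dimension $n+2$ by $\lambda$, and use (10) in that dimension:

$$
(\lambda+1)DP-(n+1)\lambda P-R\lambda\tilde\varphi=c\,\big(\tilde y\tilde\varphi-(\lambda+1)P\big).
$$

By (14) and (10), the left side equals

$$(R+by)\varphi-nP-(2n+1-b+R\varepsilon)\lambda P .$$

By (a), the functions $P,\varphi,\lambda P$ are linearly independent. Comparing coefficients gives

$$
c\tilde y=R+by,\qquad c=n+\varepsilon(R+by),\qquad c=2n+1-b+R\varepsilon .
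$$

Thus $\varepsilon by=n+1-b$ and $c=A$. Since $\tilde b=n+2-R\tilde q+R\tilde y$, the first two formulas of (6) follow.

Next evaluate $\tilde Q=P$ at $\lambda=0$. By (12) and (16),

$$\tilde\kappa\tilde u\tilde y=\frac Mu=\frac{\kappa u(R+by)}n .$$

Hence $\tilde u=Au/(n+1)$, and so $\tilde M'=A^2M'/(n(n+1))$. Applying (16) in both dimensions gives the third formula of (6).

By Section 4, the functions $w$, $M_2=N+w$, $y_2=N'/w$ and $b_2=Ry_2+3-w$ lie in $\mathbb Q(R,N,N',N'')$. By (6), so does $M_n$ for every even $n$.

Finally, suppose that $M_n$ is algebraic. Being meromorphic on $\mathbb C$, it is rational. Then $p=M''/(2M')$ and $b$ are rational, and so is $y$, by (16). As $R\to\infty$, the left side of (18) is then $O(R^{-2})$. Since $y>0$, comparing leading terms forces $y\to1$.

Write $y=1+\sum_{j\ge1}a_jR^{-j}$. The coefficient of $R^{1-j}$ in (18) expresses $4a_j$ as a polynomial over $\mathbb Q$ in $a_1,\dots,a_{j-1}$. So every $a_j$ is rational. It follows that $y\in\mathbb Q(R)$, because the coefficients of a numerator and denominator of $y$ are the nonzero solutions of a homogeneous linear system over $\mathbb Q$. Thus $\kappa_n=1/y(0)$ is rational. For even $n$ this is impossible, since $\kappa_n$ is a nonzero rational multiple of $\pi$. ∎

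### Comparison with known results

For $n=1$ we have $y=b=1$ and $M_1=1+R$. One step of (6) gives

$$y_3=\frac{R+1}{R+2},\qquad b_3=\frac{2R+6}{R+2},\qquad M_3=1+2R+R^2+\frac{R^3}6 .$$

A second step gives

$$M_5=\frac{R^6+18R^5+135R^4+525R^3+1080R^2+1080R+360}{120(R+3)} .$$

These are the formulas of [BC].

In every dimension, (16) and (17) give the convergent expansion

$$
M_n=1+\kappa R+(\kappa^2-n)R^2+\Big(\kappa^3-\frac{(5n-1)\kappa}{3}+\frac{n^2}{3\kappa}\Big)R^3+\cdots .
$$

Substituting a formal series $\frac12R^2+c_1R+c_0+\cdots$ with $c_1>0$ into (4) forces $c_1=\frac32$ and $c_0=\frac98$, in agreement with [GGL].

## 6. Proof of Theorem 4

Notation in this section is independent of Sections 2–5. Constants $C$ depend only on $n$, and $B_r$ is the closed ball of radius $r$ about the origin.

Put $s=(n+1)/2$ and $L=(1-\Delta)^s$, and let $\|\cdot\|_t$ be the norm of $H^t(\mathbb R^n)$. Away from the origin, the convolution kernel of $L$ is a smooth function $J$. It vanishes for odd $n$. For even $n$ it is a multiple of $|x|^{-n-1/2}K_{n+1/2}(|x|)$, where $K$ is the modified Bessel function. In both cases

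$$|J(x)|\le C|x|^{-2n-1}e^{-|x|/2}.$$

Let $\mu$ be $|X|_+$ times the maximizing measure, and put $U=e^{-|\cdot|}*\mu-1$. The optimality conditions [B, Proposition 3] and the Fourier transform of $e^{-|x|}$ give

$$
U\ge0\ \text{ on }X,\qquad U=0\ \text{ on }\operatorname{supp}\mu,\qquad LU=n!\,\omega_n\,\mu-1. \tag{20}
$$

The main task is to show that $U(0)=0$ whenever $X$ contains a ball about $0$ whose radius exceeds a constant depending only on $n$.

**Step 1: a priori bounds.** Evaluating $U$ at points of $\operatorname{supp}\mu$ shows that every unit ball has $\mu$-mass at most $e^2$. Hence $|U|\le C$ on $\mathbb R^n$.

Fix a smooth function $0\le\chi\le1$, supported in $B_1$ and equal to $1$ on $B_{2/3}$. Put $\chi_r=\chi(\cdot/r)$. Then

$$
\|\chi_rU\|_s^2\le Cr^n\qquad(r\ge1). \tag{21}
$$

Indeed, let $\mu_1=\mu|_{B_{2r}}$. Its potential has squared $H^s$ norm

$$n!\,\omega_n\int e^{-|\cdot|}*\mu_1\,d\mu_1\le n!\,\omega_n\,\mu(B_{2r})\le Cr^n .$$

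Each derivative of the potential of $\mu-\mu_1$ is bounded on $B_r$, uniformly in $r$ and $X$. These two facts give (21).

**Step 2: an energy inequality.** Let $\eta,\zeta\in C_c^\infty$ be real, with $\operatorname{supp}\eta\subset X$ and $\zeta=1$ near $\operatorname{supp}\eta$. Define

$$
E(\eta)=\|\eta U\|_s^2+\int\eta^2U,\qquad \alpha(\eta)=\int|\xi|(1+|\xi|)^n|\hat\eta(\xi)|\,d\xi .
$$

Near $\operatorname{supp}\eta$, put $T=J*((1-\zeta)U)$. We claim that

$$
|T|\le\tfrac12\text{ on }\operatorname{supp}\eta\quad\Longrightarrow\quad E(\eta)\le C\alpha(\eta)^2\,\|\zeta U\|_{s-1}^2. \tag{22}
$$

The function $\eta^2U$ lies in $H^s$, is nonnegative, and vanishes on $\operatorname{supp}\mu$. Testing the equation in (20) against it gives

$$
\|\eta U\|_s^2+\int\eta^2U\,(1+T)=\big\langle[L,\eta](\zeta U),\,\eta U\big\rangle .
$$

Write $\langle\xi\rangle=(1+|\xi|^2)^{1/2}$. Since $2s-1=n$ and $s\geq1$, the mean value theorem gives

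$$
\big|\langle\xi\rangle^{2s}-\langle\xi'\rangle^{2s}\big|\le C|\xi-\xi'|\,\langle\xi-\xi'\rangle^{n}\,\langle\xi\rangle^s\langle\xi'\rangle^{s-1}.
$$

By Young's convolution inequality, the commutator term is at most $C\alpha(\eta)\|\zeta U\|_{s-1}\|\eta U\|_s$. Absorbing $\|\eta U\|_s$ into the left side proves (22).

**Step 3: $U$ is small far from the boundary.** Take $\eta=\chi_r$ and $\zeta=\chi_{2r}$. For $r\geq1$ we have $\alpha(\chi_r)\le C/r$. Since $|U|\le C$, the hypothesis of (22) holds once $r$ exceeds a constant. For such $r$, if $B_r\subset X$, then

$$\|\chi_rU\|_s^2\le Cr^{-2}\|\chi_{2r}U\|_s^2 .$$

Suppose that $B_{2^nr}\subset X$. Iterate this inequality $n$ times, then use (21) and the Sobolev embedding. We obtain

$$
\|\chi_rU\|_s+\sup_{B_{2r/3}}|U|\le Cr^{-n/2}. \tag{23}
$$

**Step 4: $U$ vanishes far from the boundary.** For $k\ge0$, choose smooth functions $0\le\eta_k\le1$, supported in $B_{1+2^{-k}}$ and equal to $1$ on $B_{1+\frac34 2^{-k}}$, whose $j$th derivatives are $O_j(2^{jk})$. Put

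$$E_k=E(\eta_k),\qquad t_0=\sup_{B_{3/2}}\big|J*((1-\eta_0^2)U)\big| .$$

By (23) and $|U|\leq C$, both $E_0$ and $t_0$ tend to $0$ as $r\to\infty$, uniformly over $X\supset B_{2^nr}$.

For $k\ge1$ we apply Step 2 with $\eta=\eta_k$ and $\zeta=\eta_{k-1}^2$. To estimate $T$, write

$$1-\zeta=(1-\eta_0^2)+\sum_{j=1}^{k-1}(\eta_{j-1}^2-\eta_j^2).$$

The function $(\eta_{j-1}^2-\eta_j^2)U$ has $L^1$ norm at most $E_{j-1}$. Its support is at distance at least $2^{-j-2}$ from $\operatorname{supp}\eta_k$. So for some $\beta=\beta(n)\ge1$,

$$
|T|\le t_0+\sum_{j=1}^{k-1}\beta^jE_{j-1}\qquad\text{on }\operatorname{supp}\eta_k. \tag{24}
$$

Next, $\|\zeta U\|_{L^1}\le E_{k-1}$ and $\|\zeta U\|_s^2\le C^kE_{k-1}$. Splitting the Fourier integral at $|\xi|=\Lambda\ge1$ gives

$$
\|\zeta U\|_{s-1}^2\le C^k\Lambda^{-2}E_{k-1}+C\Lambda^{2n-1}E_{k-1}^2 .
$$

If $0<E_{k-1}\le1$, take $\Lambda=E_{k-1}^{-1/(2n+1)}$. If $E_{k-1}=0$, the left side is zero. We also have $\alpha(\eta_k)\le C^k$. Put $\delta=2/(2n+1)$. After enlarging $\beta$, (22) gives

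$$
E_k\le\beta^kE_{k-1}^{1+\delta}, \tag{25}
$$

provided that $E_{k-1}\le1$ and the right side of (24) is at most $\frac12$.

Choose $\vartheta>0$ with $\beta\vartheta\le\frac12$ and $\beta\vartheta^\delta\le1$. Then choose $\varepsilon>0$ with $\beta\varepsilon\le\frac18$ and $\beta\varepsilon^\delta\le\vartheta$. Finally, fix $r=r(n)$ so large that $E_0\le\varepsilon$ and $t_0\le\frac14$.

We prove by induction that $E_k\le\varepsilon\vartheta^k$. If this holds for all indices below $k$, then the right side of (24) is at most $\frac14+2\beta\varepsilon\le\frac12$. So (25) applies and gives

$$
E_k\le\varepsilon\vartheta^{k-1}\cdot\beta\varepsilon^\delta\,(\beta\vartheta^\delta)^{k-1}\le\varepsilon\vartheta^k .
$$

Therefore $\int_{B_1}U\le E_k\to0$. Since $U$ is continuous and nonnegative on $B_1$, it vanishes there.

**Step 5: the density.** By translation, $U=0$ on the open set $\{d>\ell\}$, where $\ell=2^nr(n)$. On this set, (20) becomes

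$$n!\,\omega_n\,\mu=(1+\epsilon)\,dx,\qquad \epsilon=J*U .$$

The function $\epsilon$ is smooth there, and it vanishes for odd $n$. The function $U$ is bounded and vanishes within distance $d(x)-\ell$ of $x$. Hence $|\epsilon(x)|\le Ce^{-d(x)/2}$ whenever $d(x)\ge\ell+1$. Any $\ell_n\geq\ell+1$ with $e^{\ell_n/2}\ge C$ has the required property. ∎

## References

[B] P. Bouafia, *Magnitude and diversity of trees*, arXiv:2605.03681.

[BC] J. A. Barceló and A. Carbery, *On the magnitudes of compact sets in Euclidean spaces*, Amer. J. Math. 140 (2018).

[D] A. Dajani, *Maximum diversity and support transitions on disks and three-dimensional balls*, arXiv:2610.38031.

[GGL] H. Gimperlein, M. Goffeng and N. Louca, *The magnitude and spectral geometry*, arXiv:2201.11363.

[HNW] A. Hinrichs, P. Nickolas and R. Wolf, *A note on the metric geometry of the unit ball*, Math. Z. 268 (2011).

[La] G. E. Latta, *The solution of a class of integral equations*, J. Rational Mech. Anal. 5 (1956).

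[LM] T. Leinster and M. W. Meckes, *The magnitude of a metric space: from category theory to geometric measure theory*, arXiv:1606.00095.

[LR] T. Leinster and E. Roff, *The maximum entropy of a metric space*, Q. J. Math. 72 (2021).

[Ma] G. Matheron, *The intrinsic random functions and their applications*, Adv. Appl. Probab. 5 (1973).

[Me] M. W. Meckes, *Positive definite metric spaces*, Positivity 17 (2013).

[My] J. M. Myers, *Wave scattering and the geometry of a strip*, J. Math. Phys. 6 (1965).

[P] V. S. Pendyala, *Thirteen results in magnitude theory*, arXiv:2610.13958.

[TW] C. A. Tracy and H. Widom, *Level spacing distributions and the Bessel kernel*, Comm. Math. Phys. 161 (1994).

[W] S. Willerton, *The magnitude of odd balls via Hankel determinants of reverse Bessel polynomials*, arXiv:1708.03227.
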